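\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{The Dirac--Schwinger correction for relativistic and
non-relativistic molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the term of order $Z^{5/3}$ in the ground state energy of a
neutral molecule of total nuclear charge $Z$, for nuclei at mutual
distances of order $Z^{-1/3}$ or more. The kinetic energy may be
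non-relativistic or pseudo-relativistic, and the expansion is uniform up
to and including the critical coupling $2/\pi$. Nothing is assumed about
the classical motion: we prove that in the Thomas--Fermi potential of
every neutral molecule the periodic orbits of zero energy have measure
zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The ground state energy of a large neutral molecule is given to order
$Z^{7/3}$ by Thomas--Fermi theory and to order $Z^2$ by the Scott
correction. The subject of this paper is the next term. We work in the
model of Solovej, S\o rensen and Spitzer \cite{SSS}, which contains the
non-relativistic theory as a special case.

Put $T_\beta(p)=\sqrt{\beta^{-1}p^2+\beta^{-2}}-\beta^{-1}$ for $\beta>0$,
and $T_0(p)=p^2/2$. Consider $M$ nuclei with charges $Z_k=Zz_k$ at the
points $R_k=Z^{-1/3}r_k$, where $Z$ is an integer and $\sum_kz_k=1$. The
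Hamiltonian of the neutral molecule, with fine-structure constant
$\alpha\ge0$, is
\[
 H(\mathbf Z,\mathbf R;\alpha)=\sum_{j=1}^Z\Big(T_{\alpha^2}(-i\nabla_j)
 -\sum_{k=1}^M\frac{Z_k}{|x_j-R_k|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\]
on $\bigwedge^ZL^2(\R^3;\mathbb C^2)$. We assume
$\max_kZ_k\alpha\le2/\pi$, which is the condition for stability. All
operators are Friedrichs extensions from $C_0^\infty$. The bottom of the
spectrum is denoted by $E(\mathbf Z,\mathbf R;\alpha)$.

Let $V_k(x)=z_k|x-r_k|^{-1}$ and $V=\sum_kV_k$. We write $\rho$, $W$ and
$E^{\rm TF}(\mathbf z,\mathbf r)$ for the density, potential and energy of
the neutral Thomas--Fermi molecule with charges $z_k$ at $r_k$, so that
\[
 W=V-\rho*|x|^{-1},\qquad \rho=(2W)^{3/2}/(3\pi^2).
\]
The main theorem of \cite{SSS} states that
\begin{equation}\label{eq:SSS}
 E(\mathbf Z,\mathbf R;\alpha)=Z^{7/3}E^{\rm TF}(\mathbf z,\mathbf r)
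 +2\sum_kZ_k^2\cS(Z_k\alpha)+O(Z^{2-1/30}).
\end{equation}
Here $\cS$ is continuous on $[0,2/\pi]$ and $\cS(0)=1/4$. By
\cite[Corollary~6]{SSS}, with $[s]_-=\min\{s,0\}$,
\begin{equation}\label{eq:S}
 \cS(a)=\lim_{t\downarrow0}\Big(\Tr\big[T_{a^2}(-i\nabla)-|x|^{-1}+t\big]_-
 -\iint\big[\tfrac12p^2-|x|^{-1}+t\big]_-\frac{dx\,dp}{(2\pi)^3}\Big).
\end{equation}
Our main result identifies the remainder in \eqref{eq:SSS}.

\begin{thm}[\bf Three-term expansion]\label{thm:main}
Fix $M$ and $z_0,r_0>0$. Suppose that $z_k\ge z_0$, that
$|r_k-r_l|\ge r_0$ for $k\ne l$, and that
$0\le\max_kZ_k\alpha\le2/\pi$. Then, as $Z\to\infty$,
\begin{align*}
 E(\mathbf Z,\mathbf R;\alpha)={}&Z^{7/3}E^{\rm TF}(\mathbf z,\mathbf r)
 +2\sum_{k=1}^MZ_k^2\cS(Z_k\alpha)-\frac{11}{9\pi^3}\,Z^{5/3}\int W^2\\
 &-\frac{\sqrt2}{7\pi^2}\,(Z\alpha)^2Z^{5/3}
 \int\Big(W^{7/2}-\sum_{k=1}^MV_k^{7/2}\Big)+o(Z^{5/3}),
\end{align*}
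uniformly in $\mathbf z$, $\mathbf r$ and $\alpha$.
\end{thm}

\begin{remark}
\begin{enumerate}
\item[(i)] The coefficient $\frac{11}{9\pi^3}\int W^2$ equals
$\frac{11}{12}(3/\pi)^{1/3}\int\rho^{4/3}$. Nine elevenths of it is the
exchange energy of Dirac \cite{Dirac}, and the rest is the correction of
Schwinger \cite{Schwinger}.
\item[(ii)] The last integral converges, because $W-V_k$ is bounded near
$r_k$.
\item[(iii)] The theorem is new also for $\alpha=0$ when $M\ge2$ and
$\mathbf r$ is fixed. It shows that the optimal exponent for the
remainder in \eqref{eq:SSS} is $5/3$.
\item[(iv)] The proof gives no rate in the term $o(Z^{5/3})$, and we do
not treat ions.
\end{enumerate}
\end{remark}

The leading term goes back to Lieb and Simon \cite{LS}. The
non-relativistic Scott correction is due to Hughes \cite{Hughes} and
Siedentop and Weikard \cite{SW} for atoms, and to Ivrii and Sigal
\cite{IS} for molecules. For relativistic atoms see also Frank, Siedentop
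and Warzel \cite{FSW}. Fefferman and Seco \cite{FS2} obtained the term of
order $Z^{5/3}$ for non-relativistic atoms. Its extension to molecules,
with the relativistic correction of the same order, is mentioned as an
open problem in \cite{SSS}.

The closest earlier work is that of Ivrii \cite{I1,I2}. Theorem~4.1 of
\cite{I2} improves the remainder in \eqref{eq:SSS} to $O(Z^{5/3})$. Under
the subcritical condition $Z_k\alpha\le2/\pi-\e$ it also gives Dirac,
Schwinger and relativistic terms, with the remainder
\[
 O\big(Z^{5/3}r_{\min}^{-\delta}+Z^{5/3-\delta}\big),\qquad
 r_{\min}=\min_{k\ne l}|r_k-r_l|.
\]
This determines the third term only when $r_{\min}\to\infty$, that is,
when the molecule separates into atoms on the Thomas--Fermi scale. The
same restriction is present in the non-relativistic paper \cite{I1}.
Theorem~\ref{thm:main} removes both this restriction and the subcritical
condition. In their own regime, Ivrii's results give a rate and also
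cover ions.

\subsection{Main classical and semi-classical results}

If the periodic classical orbits at the Fermi energy had positive
measure, they could contribute an oscillating term of order $Z^{5/3}$.
For atoms this is ruled out by \cite{FS1}; see also \cite{HKSW}. For
molecules we prove the following in Section~\ref{sec:orbits}.

\begin{thm}[\bf Non-periodicity]\label{thm:orbits}
Let $W$ be the Thomas--Fermi potential of a neutral molecule with
arbitrary positive charges at arbitrary distinct points. The periodic
points of the Hamiltonian flow of $\frac12p^2-W(x)$ have measure zero in
the surface $\Sigma=\{\frac12p^2=W(x)\}$.
\end{thm}

By analyticity, the alternative is that almost all orbits are closed. We
exclude this by studying orbits close to one that bounces between two
nuclei. The expansion of $W$ at a nucleus contains the term
$|x-r_k|^{1/2}$ with a positive coefficient. Each near-collision therefore
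adds a divergent quantity to the third derivative of the flow. These
quantities have the same sign and cannot cancel.

Theorem~\ref{thm:orbits} is used in the following one-body result. We put
\[
 \beta=\kappa^2h^2,\qquad T=T_\beta(-ih\nabla),\qquad H_U=T-U
 \quad\text{on }L^2(\R^3),
\]
and $D(n)=\frac12\iint n(x)n(y)|x-y|^{-1}dx\,dy$. A density matrix is a
trace class operator $0\le\gamma\le1$, and $\rho_\gamma$ is its density.

\begin{thm}[\bf Three-term semi-classics]\label{thm:sc}
Let $\mathbf z,\mathbf r$ be as in Theorem~\ref{thm:main}, and let
$0\le\kappa\max_kz_k\le2/\pi$. Then, uniformly as $h\to0$,
\begin{align*}
 \Tr[H_W]_-={}&-\frac{2\sqrt2}{15\pi^2h^3}\int W^{5/2}
 +\frac1{h^2}\sum_kz_k^2\cS(\kappa z_k)-\frac1{9\pi^3h}\int W^2\\
 &-\frac{\sqrt2\,\kappa^2}{14\pi^2h}\int\Big(W^{7/2}-\sum_kV_k^{7/2}\Big)
 +o(h^{-1}).
\end{align*}
For small $h$ there is a density matrix $\gamma$ of finite rank with
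\begin{equation}\label{eq:trial}
\begin{gathered}
 2\Tr\gamma\le h^{-3},\qquad D(2h^3\rho_\gamma-\rho)=o(h^2),\\
 \Tr(H_W\gamma)=\Tr[H_W]_-+o(h^{-1}).
\end{gathered}
\end{equation}
\end{thm}

The proof uses the multi-scale analysis of \cite{IS}, local comparison
with smooth operators and scaling in the spirit of Sobolev
\cite{Sobolev}, and the Tauberian argument of Duistermaat and Guillemin
\cite{DG}. Near the nuclei the local errors are too large to be summed.
We reduce them by a commutator identity built from the time since
perihelion on a Kepler parabola. The exchange energy is treated by the
strategy of Bach \cite{Bach} and Graf and Solovej \cite{GS}. The critical
coupling is reached with the Hardy--Lieb--Thirring inequality of Frank,
Lieb and Seiringer \cite{FLS}.

\section{Preliminaries}

Until Section~\ref{sec:orbits} the parameters are as in
Theorem~\ref{thm:sc} and $h$ is small. In particular $\beta\le Ch^2$.
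Constants $C,c>0$ are uniform in these parameters. The function
\[
 d(x)=\Big(\sum_k|x-r_k|^{-2}\Big)^{-1/2}
\]
is smooth off the nuclei and comparable to the distance from them. Fix a
non-increasing function $\vartheta$, equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$, such that $\sqrt\vartheta$ and $\sqrt{1-\vartheta}$
are smooth. We put $\vartheta_\ell=\vartheta(d/\ell)$.

\subsection{Analytic tools}

Let $j(t)=\min\{h^2t^{5/3},t^{4/3}\}$. For $U,t\ge0$, Young's inequality
gives
\begin{equation}\label{eq:young}
 Ut\le\e j(t)+C_\e(h^{-3}U^{5/2}+U^4).
\end{equation}

\begin{thm}[\bf Daubechies and Hardy--Lieb--Thirring inequalities]
For density matrices $\gamma$ and functions $U\ge0$,
\begin{gather}
 \Tr(T\gamma)\ge c\int j(\rho_\gamma),\qquad
 \Tr\one(T-U<0)\le C\int(h^{-3}U^{3/2}+U^3),\label{eq:daub}\\
 \Tr\Big(\Big(\sqrt{-\Delta}-\frac2{\pi|x|}\Big)\gamma\Big)
 \ge c\int\rho_\gamma^{4/3}.\label{eq:HLT}
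\end{gather}
\end{thm}

The bounds \eqref{eq:daub} are from \cite{Daub}. Inequality
\eqref{eq:HLT} is the dual form of \cite[Theorem~2.1]{FLS} for the sum of
the eigenvalues. We also use the Hardy--Littlewood--Sobolev inequality
$D(n)\le C\|n\|_{6/5}^2$.

For a real bounded Lipschitz function $\theta$ we have
$\theta T\theta=\frac12(\theta^2T+T\theta^2)+L_\theta$. If $\beta=0$, then
$L_\theta=h^2|\nabla\theta|^2/2$. If $\beta>0$, then by
\cite[Theorem~13 and its proof]{SSS} the kernel of $L_\theta$ is
non-negative and at most
\[
 Ch^2\lambda^{-1}(\theta(x)-\theta(y))^2|x-y|^{-4}e^{-|x-y|/2\lambda},
 \qquad\lambda=h\sqrt\beta .
\]
Schur's test gives in both cases
\begin{equation}\label{eq:IMS}
 \pm L_\theta\le Ch^2\|\nabla\theta\|_\infty^2
 \exp\big(-ch^{-2}\dist(x,\supp\nabla\theta)\big).
\end{equation}

We call a potential $U$ \emph{admissible} if
\[
 |\partial^\eta(U-V)|\le C_\eta\min\{d,1\}^{-|\eta|}\quad\text{for all }\eta,
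 \qquad\int U_+^{3/2}\le C.
\]
We also use this notion with only one nucleus $r_k$ present; then $V=V_k$
and $d=|x-r_k|$. Let $\Pi=\one(H_U<0)$. The next lemma is proved in
Appendix~\ref{app}.

\begin{lemma}[\bf A priori bounds]\label{lem:apriori}
If $U$ is admissible, then $H_U\ge-Ch^{-2}$ and $\Tr\Pi\le Ch^{-3}$. For
every density matrix $\gamma$,
\[
 \Tr(H_U\gamma)\ge c\int j(\rho_\gamma)
 -Ch^{-3}\int_{\{\rho_\gamma>0\}}U_+^{5/2}-Ch^{-2}.
\]
\end{lemma}

Evaluating the definition of $L_\theta$ in the eigenfunctions of $H_U$
gives
\begin{equation}\label{eq:IMS2}
 \Tr(H_U\theta\Pi\theta)=\Tr(\theta^2[H_U]_-)+\Tr(L_\theta\Pi).
\end{equation}

\subsection{Thomas--Fermi theory}\label{sec:TF}

We recall some facts from \cite{LS,L1,BL} and \cite[Section~2.2]{SSS}.
Off the nuclei, $W$ is real analytic and satisfies
\begin{equation}\label{eq:TF}
 \Delta W=c_0W^{3/2},\qquad c_0=8\sqrt2/(3\pi).
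\end{equation}
It is the only positive solution that vanishes at infinity and has $W-V$
bounded. We have $\int\rho=\sum_kz_k$ and
\begin{equation}\label{eq:ETF}
 E^{\rm TF}(\mathbf z,\mathbf r)+D(\rho)=-\frac{4\sqrt2}{15\pi^2}\int W^{5/2}.
\end{equation}
With $f(\ell)=\min\{\ell^{-1/2},\ell^{-2}\}$,
\begin{equation}\label{eq:Wbounds}
 W\ge cf(d)^2,\qquad|\partial^\eta W|\le C_\eta f(d)^2d^{-|\eta|},\qquad
 |W-V|\le C.
\end{equation}
The lower bound holds because $W$ dominates each atomic potential, by
Teller's lemma. Finally, for a fixed molecule, the Sommerfeld asymptotics
and interior elliptic estimates give
\begin{equation}\label{eq:somm}
 |x|^{|\eta|}\partial^\eta\big(|x|^4W-C_S\big)\to0\quad(|x|\to\infty),
 \qquad C_S=(12/c_0)^2.
\end{equation}

\begin{lemma}[\bf Expansion at a nucleus]\label{lem:exp}
For $|x-r_k|\le r_0/2$,
\[
 W=V_k+A_k+B_k|x-r_k|^{1/2}+e_k,\qquad
 |\partial^\eta e_k|\le C_\eta|x-r_k|^{1-|\eta|},
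\]
with constants $|A_k|\le C$ and $B_k=\frac43c_0z_k^{3/2}>0$.
\end{lemma}

\begin{proof}
Let $r_k=0$. By \eqref{eq:TF}, \eqref{eq:Wbounds} and rescaled interior
estimates, $\partial^\eta(W-V_k)=O(|x|^{-|\eta|})$. Hence the bounded
function $w=W-V_k-B_k|x|^{1/2}$ has
$\Delta w=c_0(W^{3/2}-V_k^{3/2})$ and
$\partial^\eta\Delta w=O(|x|^{-1/2-|\eta|})$. So $\Delta w\in L^4$ and
$w\in C^1$. Put $A_k=w(0)$ and apply the interior estimates to
$e_k=w-A_k=O(|x|)$.
\end{proof}

In particular $W$ is admissible. To prove the uniform statements in
Theorems~\ref{thm:main} and \ref{thm:sc}, it suffices to take a sequence
of parameters with $h\to0$ and prove them along a subsequence. We may
therefore assume that $\mathbf z$ converges and that each $r_k-r_l$
converges or tends to infinity. This groups the nuclei into
\emph{clusters}. Translate one cluster to the origin. By
\eqref{eq:Wbounds} and uniqueness, $W$ converges in $C^\infty_{\rm loc}$,
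off the nuclei, to the Thomas--Fermi potential $W_\infty$ of the limiting
cluster. The integrals of $W^2$ and $\rho$ converge to the sums of the
corresponding integrals over the clusters.

\subsection{The exchange energy}

For a density matrix $\Gamma$ on $L^2(\R^3;\mathbb C^2)$ put
\[
 \Ex(\Gamma)=\frac12\iint\frac{|\Gamma(x,y)|^2}{|x-y|}\,dx\,dy,
\]
where spins are summed. A normalised antisymmetric function $\Psi$ of
$h^{-3}$ particles has a one-particle density matrix $\Gamma_\Psi$, a
density $\rho_\Psi$, and an indirect energy
\[
 I(\Psi)=\Big\langle\Psi,\sum_{i<j}|x_i-x_j|^{-1}\Psi\Big\rangle-D(\rho_\Psi).
\]
We say that $\Gamma$ is \emph{almost minimal} if
$\Tr(H_W\Gamma)\le2\Tr[H_W]_-+o(h^{-3})$.

\begin{thm}[\bf Exchange estimate]\label{thm:exchange}
\begin{enumerate}
\item[\rm(i)] If $\Gamma$ is almost minimal, then
$h^4\Ex(\Gamma)\ge\pi^{-3}\int W^2-o(1)$.
\item[\rm(ii)] If $\int j(\rho_\Psi)\le Ch^{-3}$, then
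$h^4I(\Psi)\ge-C$. If in addition $\Gamma_\Psi$ is almost minimal, then
$h^4I(\Psi)\ge-\pi^{-3}\int W^2-o(1)$.
\end{enumerate}
\end{thm}

The proof is given in Appendix~\ref{app}.

\section{Proof of the expansion of the molecular ground state energy}

Put $h=Z^{-1/3}$ and $\kappa=Z\alpha$. A dilation transforms
$Z^{-4/3}H(\mathbf Z,\mathbf R;\alpha)$ into
\[
 \mathbf H=\sum_j\big(T_j-V(x_j)\big)+h^3\sum_{i<j}|x_i-x_j|^{-1}.
\]
By Theorem~\ref{thm:sc} and \eqref{eq:ETF}, it suffices to show that
\begin{equation}\label{eq:goal}
 \inf\operatorname{spec}\mathbf H=2\Tr[H_W]_--h^{-3}D(\rho)
 -\frac1{\pi^3h}\int W^2+o(h^{-1}).
\end{equation}
Both bounds use the identity
\begin{equation}\label{eq:square}
 \Tr((T-V)\Gamma)+h^3D(\rho_\Gamma)
 =\Tr(H_W\Gamma)-h^{-3}D(\rho)+h^{-3}D(h^3\rho_\Gamma-\rho).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} {\rm({\bf Upper bound})}]
Lieb's variational principle \cite{L2} states that
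\[
 \inf\operatorname{spec}\mathbf H\le\Tr((T-V)\Gamma)
 +h^3\big(D(\rho_\Gamma)-\Ex(\Gamma)\big)
\]
for density matrices with $\Tr\Gamma=h^{-3}$. A smaller trace is also
allowed, since the missing charge can be put into widely spread states
far away at arbitrarily small cost. Take $\Gamma=\gamma\otimes1$ with
$\gamma$ from \eqref{eq:trial}. This $\Gamma$ is almost minimal. Now
\eqref{eq:square} and Theorem~\ref{thm:exchange}(i) give the upper bound
in \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} {\rm({\bf Lower bound})}]
Choose a normalised $\Psi\in C_0^\infty$ with
$\langle\Psi,\mathbf H\Psi\rangle\le\inf\operatorname{spec}\mathbf H+1$.
By the upper bound, $\Tr((T-V)\Gamma_\Psi)\le1$. We apply
Lemma~\ref{lem:apriori} with $U=V-1$ to half the spin trace of
$\Gamma_\Psi$ and obtain $\int j(\rho_\Psi)\le Ch^{-3}$. By
\eqref{eq:square},
\begin{equation}\label{eq:lower}
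 \langle\Psi,\mathbf H\Psi\rangle\ge\Tr(H_W\Gamma_\Psi)-h^{-3}D(\rho)
 +h^3I(\Psi).
\end{equation}
The first part of Theorem~\ref{thm:exchange}(ii) and the upper bound now
show that $\Tr(H_W\Gamma_\Psi)\le2\Tr[H_W]_-+Ch^{-1}$. Thus $\Gamma_\Psi$
is almost minimal. We insert the second part of
Theorem~\ref{thm:exchange}(ii) and $\Tr(H_W\Gamma_\Psi)\ge2\Tr[H_W]_-$
into \eqref{eq:lower}. This gives the lower bound in \eqref{eq:goal}.
\end{proof}

\section{Semi-classics for potentials with Coulomb singularities}

This section contains the proof of Theorem~\ref{thm:sc}. Let $U$ be
admissible, $H=H_U$ and $\sigma(x,p)=T_\beta(p)-U(x)$. Test functions $g$
are right-continuous and vanish on $[0,\infty)$. Thus $g(H)$ has finite
rank.

All length scales are powers of $2$. Let $\ell_1$ and $R_1$ be those
closest to $h^{3/2}$ and $h^{-3/10}$. We use scales $\ell_1\le\ell\le4R_1$
if $U=W$, and $\ell_1\le\ell\le C$ otherwise. Put
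\[
 f=f(\ell),\qquad\hbar=h/(f\ell),\qquad S_\ell=\{\ell/4\le d\le4\ell\}.
\]
Then $h\le\hbar\le Ch^{1/4}$, $\beta f^2\le1$, and
$|\partial^\eta U|\le C_\eta f^2\ell^{-|\eta|}$ on $S_\ell$. A
\emph{symbol of scale $\ell$} is a function $a(x,p)$ supported in
$\{\ell/2\le d\le2\ell\}$ such that, for some fixed $n$,
\[
 |\partial_x^\eta\partial_p^\nu a|\le C_{\eta\nu}\ell^{-|\eta|}f^{-|\nu|}
 \langle p/f\rangle^{n-|\nu|}.
\]
An example is $\phi_\ell=\vartheta_\ell-\vartheta_{\ell/2}$. With $a^w$
the $h$-Weyl quantisation, define
\begin{align*}
 \cE(a,g)&=\Tr(a^wg(H))-(2\pi h)^{-3}\iint a\,g(\sigma),\\
 \cE_2(a,g)&=h^2(2\pi h)^{-3}\iint a\,g^{[2]},\\
 g^{[2]}&=\tfrac18g''(\sigma)\sum_{i,j}T_{ij}U_{ij}
 +\tfrac1{24}g'''(\sigma)\sum_{i,j}(T_iT_jU_{ij}-T_{ij}U_iU_j).
\end{align*}
The subscripts denote derivatives of $T_\beta(p)$ and $U(x)$. If $g$ is
not smooth, $g^{[2]}$ is read as a distribution; this will only happen at
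levels where $\nabla_p\sigma\ne0$. The following theorem is proved in
Section~\ref{sec:local}.

\begin{thm}[\bf Local semi-classics]\label{thm:local}
Let $a$ be a symbol of scale $\ell$, and put $g_f(s)=g(f^2s)$.
\begin{enumerate}
\item[\rm(a)] Both terms in $\cE(a,g)$ are $O(\hbar^{-3}\|g\|_\infty)$.
\item[\rm(b)] If $g_f$ is smooth and its derivatives obey fixed
polynomial bounds, then $\cE_2(a,g)=O(\hbar^{-1})$ and
$\cE(a,g)=\cE_2(a,g)+O(1)$.
\item[\rm(c)] Suppose that $U\ge2cf^2$ on $S_\ell$ and that $g_f$ is
affine on $(-\infty,-c)$. Then, for $m=0,1,2$,
\[
 |\cE(a,g)-\cE_2(a,g)|\le C\hbar^{m-2}\|g_f^{(m+1)}\|,\quad
 |\cE_2(a,g)|\le C\hbar^{-1}\sup_{[-2c,0]}|g_f|,
\]
where $\|\cdot\|$ is the total variation norm.
\item[\rm(d)] If $U\ge2cf^2$ on $S_\ell$, then for
$\ell/2\le d(x)\le2\ell$,
\[
 \rho_\Pi(x)=(2\pi h)^{-3}\big|\{p:\sigma(x,p)<0\}\big|
 +O(\ell^{-3}\hbar^{-2}).
\]
\item[\rm(e)] If $U=W$ and $\ell$ is fixed, then
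\[
 \cE(a,\one_{(-\infty,0)})=o(h^{-2}),\qquad
 \cE(a,[\,\cdot\,]_-)=\cE_2(a,[\,\cdot\,]_-)+o(h^{-1}).
\]
\item[\rm(f)] Let $\Lambda>0$, and suppose that $U\le\Lambda-c$ on the
$c$-neighbourhood of a set $O$. Then normalised eigenfunctions with
eigenvalue at most $-\Lambda$ are $O(h^\infty)$ in $H^2(O)$.
\end{enumerate}
\end{thm}

To express the phase space integrals, put
\[
 P_g(s)=\int g(\tfrac12p^2-s)\frac{dp}{(2\pi)^3},\qquad
 Q_g(s)=\frac58\int p^2g(\tfrac12p^2-s)\frac{dp}{(2\pi)^3},
\]
and $\cW_g=h^{-3}(P_g+\beta Q_g)$. The set $\{T_\beta<s\}$ has volume
$\frac{4\pi}3(2s+\beta s^2)^{3/2}$. Hence, for $g$ of bounded variation
and $\beta s\le C$,
\begin{equation}\label{eq:weyl}
 (2\pi h)^{-3}\int g(T_\beta(p)-s)\,dp=\cW_g(s)+O(hs_+^{7/2}).
\end{equation}
For $s=U(x)$ the error has integral $O(1)$ over $\{d\ge\ell_1\}$. For
$g=[\,\cdot\,]_-$ we write $P_-$ and $Q_-$. They are
\begin{equation}\label{eq:PQ}
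 P_-(s)=-\frac{2\sqrt2}{15\pi^2}s_+^{5/2},\qquad
 Q_-(s)=-\frac{\sqrt2}{14\pi^2}s_+^{7/2}.
\end{equation}

\begin{lemma}[\bf The innermost and outermost regions]\label{lem:ends}
For admissible $U$,
\begin{equation}\label{eq:inner}
 \int_{d\le2\ell_1}\rho_\Pi\le Ch^{-3/4},\qquad
 \|\rho_\Pi\one_{d\le2\ell_1}\|_{6/5}\le Ch^{-3/2}.
\end{equation}
For $U=W$,
\begin{equation}\label{eq:outer}
 \Tr\big((1-\vartheta_{R_1})[H]_-\big)=O(h^{-9/10}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta^2=\vartheta_{2\ell_1}$. By \eqref{eq:IMS},
Theorem~\ref{thm:local}(a) and $\Tr\Pi\le Ch^{-3}$,
\[
 \Tr(L_\theta\Pi)\le Ch^2\ell_1^{-2}h^{-3}\ell_1^{3/2}\le Ch^{-7/4}.
\]
Then \eqref{eq:IMS2} and Lemma~\ref{lem:apriori} give
$\int j(\theta^2\rho_\Pi)\le Ch^{-9/4}\le C\ell_1^3j(t_0)$, where
$t_0=h^{-21/4}$. For $1\le q\le4/3$ the function $j(t)/t^q$ is
non-decreasing, so $t^q\le t_0^q(1+j(t)/j(t_0))$. Therefore
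$\int_{d\le2\ell_1}\rho_\Pi^q\le Ct_0^q\ell_1^3$, which gives
\eqref{eq:inner}.

Now let $\theta^2=1-\vartheta_{R_1}$. By \eqref{eq:IMS2}, \eqref{eq:daub},
\eqref{eq:young} and \eqref{eq:IMS},
\[
 0\ge\Tr(\theta^2[H]_-)\ge-Ch^{-3}R_1^{-7}-Ch^{-1}R_1^{-2}.\qedhere
\]
\end{proof}

The next lemma treats bounded test functions, for which there is no Scott
term. Here and below, $\Delta U$ is the pointwise Laplacian off the nuclei.

\begin{lemma}[\bf Bounded test functions]\label{lem:bounded}
Let $F$ be smooth and supported in $(-\infty,-c]$. Let either $U=W$ and
$G=[\,\cdot\,]_--F$, or $U=V_k-c$ and $G=-F$. Suppose that $G$ is constant
near $-\infty$. Then
\[
 \Tr G(H)=\int\cW_G(U)+\frac1{24h}\int P_G''(U)\Delta U+o(h^{-1}).
\]
The estimate is uniform when $G'$ has support in a fixed interval and the
derivatives of $F$ obey fixed bounds on that interval.
\end{lemma}

\begin{proof}
Fix a small $\ell_0$ and a large $R_0$. We split the trace by
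\[
 1=\vartheta_{\ell_1}+(\vartheta_{\ell_0}-\vartheta_{\ell_1})
 +(\vartheta_{R_0}-\vartheta_{\ell_0})+(1-\vartheta_{R_0}).
\]
As $s\to\infty$ we have $P_G=O(s^{3/2})$, $Q_G=O(s^{5/2})$ and
$P_G''=O(s^{-1/2})$. Together with \eqref{eq:inner}, this shows that
$\vartheta_{\ell_1}$ contributes $O(h^{-3/4})$ to the trace and to
$\int\cW_G(U)$.

\smallskip\noindent{\bf Step 1: Near a nucleus.}
Let $\chi=\vartheta_{\ell_0}-\vartheta_{\ell_1}$. We claim that
\begin{equation}\label{eq:near}
 \cE(\chi,G)=O(h^{-1}\ell_0^{1/2})+o(h^{-1}).
\end{equation}
We treat each nucleus separately. Place it at the origin and call its
charge $z$. Put $\sigma_K=\frac12p^2-z/|x|$ and
\[
 b=\frac{x\cdot p}{3z^2}\big(z|x|+|x\times p|^2\big),\qquad
 b_1=\frac2{3z^2}\big(2z|x|+|x\times p|^2\big).
\]
On a parabolic Kepler orbit, $b$ is the time since perihelion (Barker's
equation). We use the bracket
$\{\sigma,b\}=\nabla_p\sigma\cdot\nabla_xb-\nabla_x\sigma\cdot\nabla_pb$.
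The quantity $x\times p$ is conserved by the Kepler flow, and
$\{\sigma_K,x\cdot p\}=2\sigma_K+z/|x|$. It follows that
\[
 \{\sigma_K,b\}=1+b_1\sigma_K .
\]
With $w=\sigma-\sigma_K=(T_\beta-\frac12p^2)-(U-z/|x|)$ and
$b_2=\{w,b\}-b_1w$, we obtain
\begin{equation}\label{eq:barker}
 \{\sigma,\chi b\}=\chi+\chi b_1\sigma+\chi b_2
 +b\,\nabla T_\beta\cdot\nabla\chi .
\end{equation}

Write $\chi=\sum_{\ell_1<\ell\le\ell_0}\phi_\ell$. At these scales
$f^2=1/\ell$ and $\hbar^2=h^2/\ell$. The functions
$\ell^{-3/2}\phi_\ell b$ and $\ell^{-1}\phi_\ell b_1$ are symbols of scale
$\ell$. Since $U$ is admissible and $T_\beta-\frac12p^2$ is $\beta$ times
a symbol of order four, we have $\phi_\ell b_2=\ell a+\hbar^2a'$ with
$a,a'$ of scale $\ell$.

Theorem~\ref{thm:local}(c) with $m=1$ applies to $G$ and to
$G_1(s)=sG(s)$. It bounds $\cE(a,G)$ and $\cE(a,G_1)$ by
$C\ell^{-1}\hbar^{-1}$, for every $a$ of scale $\ell$. Using also part (a)
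for $a'$, we get
\[
 \cE(\phi_\ell b_2,G)=O(\hbar^{-1}),\qquad
 \cE(\phi_\ell b_1,G_1)=O(\hbar^{-1}).
\]
The operators $A=(\phi_\ell b)^w$ and $A_1=(\phi_\ell b_1)^w$ are
differential operators supported away from the nuclei. The Weyl calculus
gives
\[
 \tfrac ih[H,A]=\{\sigma,\phi_\ell b\}^w+\hbar^2a^w,\qquad
 \tfrac12(HA_1+A_1H)=(\phi_\ell b_1\sigma)^w+\hbar^2a_1^w,
\]
with $a,a_1$ of scale $\ell$, up to errors $O(h^\infty)$ in norm. The
eigenfunctions of $H$ are smooth off the nuclei, so $\Tr([H,A]G(H))=0$.
Also $\iint\{\sigma,\phi_\ell b\}G(\sigma)=0$. By part (a), therefore,
\[
 \cE(\{\sigma,\phi_\ell b\},G)=O(\hbar^{-1}),\qquad
 \cE(\phi_\ell b_1\sigma,G)=\cE(\phi_\ell b_1,G_1)+O(\hbar^{-1}).
\]
The sum of $\hbar^{-1}=h^{-1}\ell^{1/2}$ over these scales is
$O(h^{-1}\ell_0^{1/2})$.

The last term in \eqref{eq:barker} is the sum of a symbol of scale
$\ell_1$ and a symbol $a$ of scale $\ell_0$. The first contributes
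$O(h^{-3/4})$ by part (a). For the second, parts (b) and (e) give
$\cE(a,G)=\cE_2(a,G)+o(h^{-1})$, and part (c) gives
$\cE_2(a,G)=O(h^{-1}\ell_0^{1/2})$. This proves \eqref{eq:near}.

\smallskip\noindent{\bf Step 2: The bulk.}
Let $\phi=\vartheta_{R_0}-\vartheta_{\ell_0}$. By parts (b) and (e),
$\cE(\phi,G)=\cE_2(\phi,G)+o(h^{-1})$. Since $\beta\to0$, we may evaluate
$\cE_2$ at $\beta=0$ with an error $o(h^{-1})$. Integration by parts in
$p$ then gives
\[
 (2\pi)^{-3}\int G^{[2]}dp=\tfrac1{12}P_G''(U)\Delta U
 +\tfrac1{24}P_G'''(U)|\nabla U|^2.
\]
After an integration by parts in $x$,
\begin{align*}
 h\,\cE(\phi,G)&=\frac1{24}\int P_G''(U)
 \big(\phi\Delta U-\nabla\phi\cdot\nabla U\big)+o(1)\\
 &=\frac1{24}\int P_G''(U)\Delta U+O(\ell_0^{1/2}+R_0^{-5})+o(1).
\end{align*}

\smallskip\noindent{\bf Step 3: Far from the nuclei.}
On $\{d\ge R_0\}$ the function $F$ contributes $O(h^\infty)$ to the trace,
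by part (f), and nothing to the integrals. If $U=W$ we must also consider
$[\,\cdot\,]_-$. For $R_0<\ell\le R_1$, part (c) gives
\[
 \cE(\phi_\ell,[\,\cdot\,]_-)=O(f^2\hbar^{-1})=O(h^{-1}\ell^{-5}).
\]
The region beyond $R_1$ contributes $O(h^{-9/10})$ to the trace, by
\eqref{eq:outer}, and the same to $\int\cW_G(W)$.

We add the contributions and use \eqref{eq:weyl}. The lemma follows on
letting first $h\to0$, and then $\ell_0\to0$ and $R_0\to\infty$.
\end{proof}

\begin{lemma}[\bf Hydrogen to third order]\label{lem:hydrogen}
Let $F$ be smooth, with $F=0$ on $[-c,\infty)$ and $F'=1$ on
$(-\infty,-C]$. Then, uniformly for $F$ with fixed bounds on its
derivatives,
\[
 \Tr F(H_{V_k})=\int\big(\cW_F(V_k)-\beta h^{-3}Q_-(V_k)\big)
 +h^{-2}z_k^2\cS(\kappa z_k)+o(h^{-1}).
\]
\end{lemma}

\begin{proof}
Keep $\kappa$ and $z_k$ fixed, and let $X_F(h)$ be $h^2$ times the
difference between the trace and the integral. Put $F_4(s)=4F(s/4)$. The
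operator $H_{V_k}$ with parameter $h$ is unitarily equivalent to four
times the same operator with parameter $2h$. The integral scales in the
same way, so $X_{F_4}(h)=X_F(2h)$.

The function $F-F_4$ is constant near $-\infty$, and $\Delta V_k=0$ off
the nucleus. We apply Lemma~\ref{lem:bounded} after a small shift of the
energy. It gives $X_F(h)-X_F(2h)=o(h)$, uniformly in the parameters.

Next, $F(s)=\int[s+t]_-\,\nu(t)\,dt$, where $\nu(t)=-F''(-t)$ belongs to
$C_0^\infty(0,\infty)$ and has integral $1$. The operator $H_{V_k}$ is
unitarily equivalent to
$z_k^2h^{-2}(T_{\kappa^2z_k^2}(-i\nabla)-|x|^{-1})$. Thus \eqref{eq:S}
shows that $X_F(h)\to z_k^2\cS(\kappa z_k)$ as $h\to0$. Consequently
\[
 X_F(h)-z_k^2\cS(\kappa z_k)
 =\sum_{n\ge0}\big(X_F(2^{-n}h)-X_F(2^{-n-1}h)\big)=o(h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
Fix a smooth $F_1\le0$ with $F_1(s)=s$ for $s\le-2$ and $F_1(s)=0$ for
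$s\ge-1$. For a large fixed $\Lambda$ put $F(s)=\Lambda F_1(s/\Lambda)$
and $G=[\,\cdot\,]_--F$. Lemma~\ref{lem:bounded} gives $\Tr G(H_W)$. It
remains to find $\Tr F(H_W)$ and to construct $\gamma$.

\smallskip\noindent{\bf Step 1: Decoupling of the nuclei.}
Let $u_k$ be the product of $W-V_k-A_k$ and a smooth cut-off which equals
$1$ on $B(r_k,r_0/4)$ and is supported in $B(r_k,r_0/2)$. By
Lemma~\ref{lem:exp}, $\partial^\eta u_k=O(|x-r_k|^{1/2-|\eta|})$. Put
\[
 H_{k,t}=T-V_k-A_k-tu_k,\qquad0\le t\le1.
\]
Up to a bounded additive constant, this is $H_U$ for the admissible
one-centre potential $U=V_k-1+tu_k$. We claim that
\begin{equation}\label{eq:decouple}
 \Tr F(H_W)=\sum_k\Tr F(H_{k,1})+O(h^\infty).
\end{equation}

Let $0\le\theta_k\le1$ be smooth, equal to $1$ on $B(r_k,r_0/8)$ and
supported in $B(r_k,r_0/4)$. Let $\psi$ be a normalised eigenfunction of
$H_W$ with eigenvalue $\lambda\le-\Lambda$. By
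Theorem~\ref{thm:local}(f), $\psi$ is negligible outside the balls
$B(r_k,r_0/16)$. Hence
\[
 (H_{k,1}-\lambda)\theta_k\psi=[T,\theta_k]\psi=O(h^\infty).
\]
Since $F$ is Lipschitz,
$F(H_{k,1})\theta_k\psi=F(\lambda)\theta_k\psi+O(h^\infty)$. With
$\Pi_\Lambda=\one(H_W\le-\Lambda)$, and since $F\le0$, we get
\[
 \sum_k\Tr F(H_{k,1})\le\sum_k\Tr\big(F(H_{k,1})\theta_k\Pi_\Lambda\theta_k\big)
 =\Tr F(H_W)+O(h^\infty).
\]
The reverse inequality follows in the same way, by testing $F(H_W)$
against $\sum_k\theta_k\one(H_{k,1}\le-\Lambda)\theta_k\le1$.

\smallskip\noindent{\bf Step 2: Comparison with hydrogen.}
We have $\frac d{dt}\Tr F(H_{k,t})=-\Tr(u_kF'(H_{k,t}))$. By
\eqref{eq:inner}, the region $d\le2\ell_1$ contributes $O(1)$ to the right
side. By Theorem~\ref{thm:local}(f), the region $d\ge C/\Lambda$
contributes $O(h^\infty)$.

In between, $\ell^{-1/2}\phi_\ell u_k$ is a symbol of scale $\ell$. For
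$\ell\le c/\Lambda$ we use part (c), with both $m=0$ and $m=2$. For the
boundedly many remaining scales we use part (b). This gives
\[
 |\cE(\phi_\ell u_k,F')|\le C\ell^{1/2}\Big(h^{-1}\ell^{1/2}
 +\min\{h^{-2}\ell,(\Lambda\ell)^{-2}\}\Big)
\]
for small $h$, with $C$ independent of $\Lambda$. The two entries of the
minimum agree at $\ell^{3/2}=h/\Lambda$. So the sum over
$\ell\le C/\Lambda$ is $O(\Lambda^{-1}h^{-1})$.

We now use \eqref{eq:weyl} and $\cW_{F'}=-\cW_F'$, and integrate in $t$:
\begin{align*}
 \Tr F(H_{k,1})-\Tr F(H_{k,0})={}&\int\big(\cW_F(V_k+A_k+u_k)
 -\cW_F(V_k+A_k)\big)\\&+O(\Lambda^{-1}h^{-1})+o(h^{-1}).
\end{align*}
The trace $\Tr F(H_{k,0})$ is given by Lemma~\ref{lem:hydrogen} for the
function $F(\cdot-A_k)$. For large $\Lambda$,
$\sum_k\cW_F(V_k+A_k+u_k)=\cW_F(W)$. Adding \eqref{eq:decouple} and
Lemma~\ref{lem:bounded}, we arrive at
\begin{align*}
 \Tr[H_W]_-={}&h^{-3}\int P_-(W)+h^{-2}\sum_kz_k^2\cS(\kappa z_k)
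 +\frac{\kappa^2}h\int\Big(Q_-(W)-\sum_kQ_-(V_k)\Big)\\
 &+\frac1{24h}\int\big(P_-''-P_F''\big)(W)\,\Delta W
 +O(\Lambda^{-1}h^{-1})+o(h^{-1}).
\end{align*}
Here $|P_F''(s)|\le Cs^{1/2}\one_{s\ge\Lambda}$, so
$\int P_F''(W)\Delta W=O(\Lambda^{-1})$. By \eqref{eq:TF} and
\eqref{eq:PQ}, $\frac1{24}P_-''(W)\Delta W=-W^2/(9\pi^3)$. Letting
$\Lambda\to\infty$ proves the expansion.

\smallskip\noindent{\bf Step 3: The density matrix.}
Let $\Pi=\one(H_W<0)$, $\theta^2=\vartheta_{R_1}$ and
$\gamma=\theta\Pi\theta$. The energy estimate in \eqref{eq:trial} follows
from \eqref{eq:IMS2}, \eqref{eq:IMS} and \eqref{eq:outer}.

Put $n=h^{-1}(2h^3\rho_\Pi-\rho)$. By Theorem~\ref{thm:local}(d) and
\eqref{eq:weyl},
\[
 |n|\le C\min\{d^{-2},d^{-5}\}\qquad\text{for }\ell_1\le d\le2R_1.
\]
This majorant lies in $L^1\cap L^{6/5}$. With \eqref{eq:inner} and the
lower bound in \eqref{eq:Wbounds} we find
\[
 2\Tr\gamma\le h^{-3}-ch^{-3}R_1^{-3}+Ch^{-2}\le h^{-3}.
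\]

Finally, $h^{-1}(2h^3\rho_\gamma-\rho)=\theta^2n-h^{-1}(1-\theta^2)\rho$.
The last term has $L^{6/5}$-norm $O(h^{-1}R_1^{-7/2})=o(1)$. By
\eqref{eq:inner} and the majorant, the part of $\theta^2n$ outside
$K=\{\ell_0\le d\le R_0\}$ has arbitrarily small $L^{6/5}$-norm if
$\ell_0$, $1/R_0$ and $h$ are small. On $K$ the function $n$ is bounded,
and by part (e) it tends weakly to zero near each cluster. The Coulomb
kernel defines a compact operator on $L^2$ of a bounded set, so
$D(n\one_K)\to0$. This proves \eqref{eq:trial}.
\end{proof}

\section{Local semi-classical estimates}\label{sec:local}

We use the semi-classical calculus as presented in
\cite[Chapters~7--11]{DS}. Uniformly for $0\le\beta\le1$, the function
$1+T_\beta$ is an order function, and
$|\partial^\nu T_\beta|\le C_\nu(1+T_\beta)\langle p\rangle^{-|\nu|}$. The
derivatives of order two and higher are bounded. The calculus and
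Egorov's theorem are therefore uniform in $\beta$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By a partition of unity with boundedly many terms, we may assume that $a$
is supported over a ball $B$ of radius $\ell/8$ whose double lies in
$S_\ell$. Rescale lengths by $\ell$ and energies by $f^2$. Then
$\ell=f=1$, and $h,\beta$ are replaced by $\hbar,\beta f^2$. Choose
$\tilde U\in C_b^\infty(\R^3)$ equal to $U$ near $\overline B$, and put
$\tilde H=T-\tilde U$. By Lemma~\ref{lem:apriori}, the number and the size
of the negative eigenvalues of $H$ are bounded by a power of
$\hbar^{-1}$.

\smallskip\noindent{\bf Step 1: Ellipticity.}
An eigenfunction $\psi$ with eigenvalue $\lambda<0$ satisfies
$(\tilde H-\lambda)\psi=0$ near $\overline B$. Suppose that
$\sigma-\lambda\ge c$ on the support of a symbol $q$ over $B$. The
elliptic parametrix, whose symbol is bounded uniformly in $\lambda$, gives
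$q^w\psi=O(\hbar^\infty)$ in every Sobolev norm. The same argument without
rescaling proves (f).

It follows that we may cut off $a$ at large $|p|$ and $g$ at large
negative energies. From now on $a\in C_0^\infty$, so that $a^w$ has trace
norm $O(\hbar^{-3})$. This proves (a).

\smallskip\noindent{\bf Step 2: Comparison with $\tilde H$.}
Let $\phi\in C_0^\infty$ equal $1$ near $\overline B$, with $U=\tilde U$
on its support. Then $H\phi=\tilde H\phi$ on $H^2(\R^3)$, and Duhamel's
formula gives
\[
 e^{-itH/\hbar}\phi a^w-\phi e^{-it\tilde H/\hbar}a^w
 =-\frac i\hbar\int_0^te^{-i(t-s)H/\hbar}[T,\phi]e^{-is\tilde H/\hbar}a^w\,ds.
\]
By Egorov's theorem, therefore,
\begin{equation}\label{eq:compare}
 e^{-itH/\hbar}a^w=e^{-it\tilde H/\hbar}a^w+O(\hbar^\infty)
 \quad\text{in trace norm},
\end{equation}
as long as the classical flow keeps $\supp a$ over the interior of
$\{\phi=1\}$. This holds for $|t|\le t_0$ with a small fixed $t_0$.

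For $g\in C_0^\infty$, Fourier inversion now gives
$g(H)a^w=g(\tilde H)a^w+O(\hbar^\infty)$. By the functional calculus,
$g(\tilde H)$ has the Weyl symbol $g(\sigma)+\hbar^2g^{[2]}+O(\hbar^3)$
over $B$. This proves (b).

\smallskip\noindent{\bf Step 3: The Tauberian argument.}
Assume $U\ge2c$, and put $I=[-3c/2,c/2]$. Then
$\partial_{|p|}\sigma\ne0$ wherever $\sigma\in I$ over $B$. The bound on
$\cE_2$ in (c) follows by integrating by parts in $|p|$.

Let $\mu(J)=\Tr(a^w\one_J(H))$. Let $\chi$ be an even Schwartz function
whose Fourier transform is supported in $(-t_0,t_0)$, and put
$\chi_\tau(s)=\tau^{-1}\chi(s/\tau)$. By \eqref{eq:compare},
$\chi_\hbar*\mu$ can be computed from $\tilde H$. We insert the short-time
parametrix of the propagator. On the diagonal the phase is
$t(\lambda-\sigma+O(t))$. For fixed $x$ and $p/|p|$, its only critical
point in $(t,|p|)$ is given by $t=0$, $\sigma=\lambda$, and it is
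non-degenerate. Stationary phase gives, uniformly for $\lambda\in I$,
\begin{equation}\label{eq:stat}
\begin{gathered}
 \chi_\hbar*\mu(\lambda)\sim(2\pi\hbar)^{-3}\sum_{n\ge0}\hbar^nk_n(\lambda),\\
 k_0(\lambda)=\Big(\int\chi\Big)\iint a\,\delta(\lambda-\sigma),
\end{gathered}
\end{equation}
with smooth $k_n$.

Choose $q\in C_0^\infty$ with $0\le q\le1$ and $q=1$ near $\supp a$. Then
$a^w=q^wa^wq^w+O(\hbar^\infty)$ in trace norm. Up to a measure of
negligible mass, $|\mu|$ is thus dominated by $\|a^w\|$ times the positive
measure $\Tr((q^w)^2\one_J(H))$. We apply \eqref{eq:stat} to the latter,
with a $\chi\ge0$ that is positive on $[-1,1]$. For $\tau=\hbar$ and
$\lambda\in I$ we obtain
\begin{equation}\label{eq:window}
 |\mu|([\lambda-\tau,\lambda+\tau])\le C\tau\hbar^{-3}
 \Big(\iint q^2\delta(\lambda-\sigma)+o(1)\Big).
\end{equation}
The constant $C$ depends on $a$ only through $\sup|a|$.

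Now take $\chi$ with $\int e^{-its}\chi(s)\,ds=1$ for $|t|\le t_0/2$.
Testing \eqref{eq:stat} against smooth functions and comparing with Step~2
shows that $k_1=0$, and that $k_2$ is the density of the functional
$g\mapsto\iint ag^{[2]}$.

By superposition it suffices to prove (c) for $(\lambda-s)_+^m$ with
$-c\le\lambda\le0$. By (b) we may multiply this function by a smooth
cut-off that equals $1$ near $[-c,0]$ and is supported inside $I$. The
resulting function $g$ satisfies
\[
 |g-\chi_\tau*g|(s)\le C\tau^m\langle(s-\lambda)/\tau\rangle^{-10}
 +O(\hbar^\infty).
\]
Hence, by \eqref{eq:window},
\begin{equation}\label{eq:tauber}
 \Big|\int g\,d\mu-\int g\,(\chi_\tau*\mu)\Big|\le C\tau^{m+1}\hbar^{-3}
 \Big(\iint q^2\delta(\lambda-\sigma)+o(1)\Big).
\end{equation}
With $\tau=\hbar$ and \eqref{eq:stat}, this proves (c).

For (d), choose $q\in C_0^\infty$ equal to $1$ near
$\{x\in B,\ \sigma\le1\}$. By Step~1,
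$\rho_\Pi(x)=\|\Pi q^w\delta_x\|^2+O(\hbar^\infty)$. We repeat the argument
with $m=0$ for the spectral measure of the vector $q^w\delta_x$. This is a
positive measure of mass $O(\hbar^{-3})$. It satisfies \eqref{eq:stat}
without the $x$-integration, since stationary phase was applied for fixed
$x$.

\smallskip\noindent{\bf Step 4: Proof of (e).}
Here $\ell$ is fixed, so we do not rescale. Near the cluster in question,
$\sigma$ converges in $C^\infty_{\rm loc}$ to $\frac12p^2-W_\infty$. Fix a
large $t_1$. Consider the points of zero energy over $\overline B$ whose
orbit under the limit flow reaches a nucleus or closes up within the time
$|t|\le t_1$. They form a compact set. By Theorem~\ref{thm:orbits} and
Lemma~\ref{lem:exceptional} below, this set has measure zero.

Given $\e>0$, we can therefore write $a=a'+a''$ with $|a'|,|a''|\le|a|$
and choose corresponding cut-offs $q',q''$ as follows. For small $h$ we
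have $\iint(q'')^2\delta(\sigma)\le\e$. The orbits of $\sigma$ starting in
$\supp q'$ stay, for $|t|\le t_1$, in a fixed compact set away from the
nuclei, and they do not close up.

For $a''$, \eqref{eq:tauber} with $\tau=h$ and $\lambda=0$ gives an error
at most $(C\e+o(1))h^{m-2}$.

For $a'$ and $q'$, choose $\tilde U$ and $\phi$ so that
\eqref{eq:compare} holds for $|t|\le t_1$. Split the symbols into pieces
of small support. Egorov's theorem then shows that $\Tr(Ae^{-itH/h})$ is
$O(h^\infty)$ for $t_0/2\le|t|\le t_1$, where $A=(a')^w$ or
$A=((q')^w)^2$. So Step~3 can be carried out with $\tau=ht_0/t_1$. The
expansion of $\chi_\tau*\mu$ and the constant in \eqref{eq:window} are
unchanged. The error for $a'$ is thus at most
$(Ct_1^{-m-1}+o(1))h^{m-2}$.

Since $t_1$ and $\e$ are arbitrary, the cases $m=0$ and $m=1$ give (e).
\end{proof}

\section{Periodic orbits in the Thomas--Fermi potential}\label{sec:orbits}

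In this section $W$ is the potential of a fixed neutral molecule and
$\Omega=\R^3\setminus\{r_1,\dots,r_M\}$. The surface $\Sigma$ is a
connected analytic manifold of dimension five. The orbits on it are, after
a change of time, those of the flow $\Phi^s$ of the Hamiltonian
\[
 \cK=p^2/(4W).
\]
This is the analytic geodesic flow of the Jacobi metric $2W\,dx^2$ on
$\Omega$. It is also the Reeb flow of the form $p\cdot dx$ on $\Sigma$.

In the coordinate $y=x/|x|^2$ the metric is $e^{2\varphi}dy^2$, with
$e^{2\varphi}=2|x|^4W$. By \eqref{eq:somm}, $\varphi$ is continuous at
$y=0$, and $|y||\nabla\varphi|+|y|^2|\nabla^2\varphi|\to0$ there. The
metric completion of $\Omega$ is thus the compact length space
$\R^3\cup\{\infty\}$. A geodesic that cannot be continued ends at a
nucleus or at $\infty$.

We regularise collisions by the Kustaanheimo--Stiefel transformation
\cite{KS}. Place the nucleus $r_k$ at the origin. The Hopf map
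$\varpi:\mathbb C^2=\R^4\to\R^3$ is quadratic, is invariant under
$u\mapsto e^{i\theta}u$, and satisfies $|\varpi(u)|=|u|^2$ and
$d\varpi\,d\varpi^T=4|u|^2$. To a point $(u,v)$ with $u\ne0$ and
$v\cdot iu=0$ we assign $(x,p)$ by
\[
 x=\varpi(u),\qquad v=d\varpi(u)^Tp.
\]
Then $p\cdot dx=v\cdot du$. The flow of
$\tilde\cK=|v|^2/(16|u|^2W(\varpi(u)))$ preserves $v\cdot iu$, and on
$\{v\cdot iu=0\}$ it projects to the flow of $\cK$. By
Lemma~\ref{lem:exp},
\begin{equation}\label{eq:KS}
 \tilde\cK=|v|^2\Big(k(u)-\frac{B_k}{16z_k^2}|u|^3\Big).
\end{equation}
Here $k$ is even, $k(0)=1/(16z_k)$, and the derivatives of $k$ up to order
four are bounded for small $u\ne0$. So $\tilde\cK$ is of class $C^{2,1}$,
and its flow is $C^1$ also through $u=0$. We call the resulting
continuation of $\Phi$ the \emph{regularised flow}. Since $\tilde\cK$ is
even in $u$ and in $v$, a regularised orbit retraces its path after a
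collision.

\begin{lemma}[\bf Incomplete geodesics]\label{lem:exceptional}
The points of $\Sigma$ whose geodesic ends at a nucleus or at $\infty$
form a set of Hausdorff dimension at most three.
\end{lemma}

\begin{proof}
The lift of a geodesic ending at a nucleus passes through the three-sphere
$\{u=0,\ \tilde\cK=1/2\}$. Modulo the circle action this is a two-sphere.
Its image under the $C^1$ flow has dimension at most three.

Near $y=0$ put $t=\log|y|$ and $\omega=y/|y|$. Let $\nu$ be the Euclidean
unit tangent of the geodesic, and let $q=\nu+\omega$. Let a dot denote
$|y|$ times the derivative with respect to Euclidean arc length. The
geodesic equations are
\[
 \dot t=-1+\tfrac12|q|^2,\qquad\dot\omega=q-\tfrac12|q|^2\omega,\qquad
 \dot q=q-\tfrac12|q|^2\omega+\epsilon,
\]
where $\epsilon=|y|(\nabla\varphi-(\nu\cdot\nabla\varphi)\nu)$. Fix a small
$\delta>0$. Choose $t_*$ such that, for $t\le t_*$, the function
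$\epsilon(t,\omega,\nu)$ and its Lipschitz constant are at most
$\delta/8$. A geodesic ending at $\infty$ eventually remains in
$\{t\le t_*\}$ for an infinite time.

Along an orbit that remains in this region we have $|q|<\delta$. Indeed,
\[
 q\cdot\dot q=|q|^2(1-|q|^2/4)+q\cdot\epsilon .
\]
If $|q|\ge\delta$ at some time, then eventually $|q|\ge\sqrt3$ and
$\dot t\ge1/2$, which is impossible.

For two such orbits put
$\Delta=|q-q'|-\frac12|(t,\omega)-(t',\omega')|$. Whenever $\Delta>0$, the
equations give
\[
 \dot\Delta\ge(\tfrac12-C\delta)|q-q'|\ge\Delta/4 .
\]
Since $\Delta\le2\delta$ for all times, we must have $\Delta\le0$. So these
orbits lie on a Lipschitz graph over the three variables $(t,\omega)$. The
points whose geodesic ends at $\infty$ lie in the preimages of this graph
under the maps $\Phi^s$ with rational $s$.
\end{proof}

The next argument is a version, for an incomplete flow, of a well-known
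dichotomy for analytic metrics; compare \cite{SV}.

\begin{lemma}[\bf Analytic dichotomy]\label{lem:dichotomy}
Suppose that the periodic points have positive measure in $\Sigma$. Then
there is an $L>0$ such that $\Phi^L$ is the identity on the whole set
$\cD\subset\Sigma$ where it is defined. The set $\cD$ is open and dense.
\end{lemma}

\begin{proof}
Every periodic orbit passes through a fixed point of one of countably many
analytic return maps, each defined on a connected piece of a transversal.
One of these maps has a set of fixed points of positive measure, so it is
the identity. A return map of a Reeb flow changes the form $p\cdot dx$ by
the differential of the return time. The return time is therefore a
constant $L$, and $\Phi^L$ is the identity on an open set.

By Lemma~\ref{lem:exceptional}, the closed set $\Sigma\setminus\cD$ has
codimension at least two. Hence $\cD$ is dense and connected, and the
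claim follows by analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
We assume the conclusion of Lemma~\ref{lem:dichotomy} and derive a
contradiction.

\smallskip\noindent{\bf Step 1: One nucleus.}
This case follows from \cite{FS1}; we give a direct argument. Put $r=e^t$
and $\psi(t)=2r^2W(r)$. Then $\psi\to0$ as $t\to\pm\infty$, and by
\eqref{eq:TF},
\[
 \psi''=3\psi'+\psi\big(2^{-1/2}c_0e^t\psi^{1/2}-2\big).
\]
At a critical point with $\psi''\ge0$, the bracket is non-negative and
increasing. The equation would then force $\psi'>0$ at all later times. So
$\psi$ has a single critical point, which is a maximum; call its value
$J_c^2$.

Orbits with angular momentum $0<J<J_c$ lie in $\cD$ and are therefore
closed. The apsidal angle
\[
 \Theta(J)=\int_{\psi>J^2}J(\psi-J^2)^{-1/2}\,dt
\]
is continuous with values in $\pi\mathbb Q$, so it is a constant $\Theta$.
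Let $r_-<r_+$ be the solutions of $2r^2W(r)=w$. Abel's inversion formula
gives, as $w\to0$,
\[
 \log\frac{r_+}{r_-}=\frac1\pi\int_w^{J_c^2}\frac{\Theta\,ds}{\sqrt{s(s-w)}}
 =\frac\Theta\pi\log\frac{4J_c^2}w+O(w).
\]
Since $r_-=\frac w{2z_1}(1+O(w))$, we get
$r_+=Aw^{1-\Theta/\pi}(1+O(w))$ for some $A>0$. By \eqref{eq:somm},
$r_+^2w\to2C_S$. So the exponent is $-1/2$, and
\begin{equation}\label{eq:tooclose}
 r^4W(r)=C_S+O(r^{-2})\qquad(r\to\infty).
\end{equation}

On the other hand, $\overline W=C_S(r+\delta)^{-4}$ satisfies
$\Delta\overline W\le c_0\overline W^{3/2}$ for $\delta>0$. For small
$\delta$ we have $W\le z_1/\delta\le\overline W$ at $r=\delta$. By the
maximum principle, $W\le\overline W$ for $r\ge\delta$. This contradicts
\eqref{eq:tooclose}.

\smallskip\noindent{\bf Step 2: A geodesic between two nuclei.}
From now on $M\ge2$. We claim that some geodesic in $\Omega$ joins two
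nuclei. If $M=2$, then $W$ is axially symmetric, and the segment from
$r_1$ to $r_2$ is such a geodesic.

Let $M\ge3$. Take shortest paths from $r_1,r_2,r_3$ to $\infty$, and on
them points $y_1,y_2,y_3$ with $|y_i|=\e$. Two of these points satisfy
$|y_i-y_j|\le\sqrt3\,\e$. Since $\varphi$ is continuous at $0$, the chord
between them is shorter than any path through $y=0$ when $\e$ is small.
So a shortest path from $r_i$ to $r_j$ avoids $\infty$. Its part up to the
next nucleus is the required geodesic.

\smallskip\noindent{\bf Step 3: Variations of the collision orbit.}
Let $\zeta^0\in\Sigma$ lie on this geodesic. Its regularised orbit bounces
between the two nuclei. Since $\cD$ is dense, it returns to $\zeta^0$ at
$s=L$. It therefore has at least one, and only finitely many, collisions
in $(0,L)$. Fix a short interval around each collision time. On these
intervals we describe nearby orbits in the coordinates $(u,v)$, lifting by
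a smooth local section at the left end point. At all other times we use
$(x,p)$.

Choose $\xi\in T_{\zeta^0}\Sigma$ such that, at the first collision, the
$u$-component of the linearised solution is not parallel to $v$. To see
that this is possible, consider the invariant manifold
$\{v\cdot iu=0,\ \tilde\cK=1/2\}$. Its tangent space at $(0,v)$ contains
$(u_1,0)$ for every $u_1\perp iv$. Take such a $u_1\ne0$ with $u_1\perp v$,
transport it backwards and project it to $\Sigma$. Lifting again changes
it only by a multiple of the generator $(iu,iv)$ of the circle action. The
$u$-component of this generator vanishes at the collision.

Now take points $\zeta^n\in\cD$ converging to $\zeta^0$. Through them take
smooth curves $\zeta^n(\e)$ in $\Sigma$, with $\zeta^n(0)=\zeta^n$, with
tangent vectors converging to $\xi$, and with three uniformly bounded
derivatives. In the coordinates in use at time $s$, put
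\[
 \zeta_m(s)=\partial_\e^m\,\Phi^s\zeta^n(\e)\big|_{\e=0},\qquad m=1,2,3.
\]
These derivatives exist, because the orbit of $\zeta^n$ has no collision.
Write $K$ for the Hamiltonian in use, $\cK$ or $\tilde\cK$. Its
derivatives up to order three are bounded along these orbits. So $\zeta_1$
and $\zeta_2$ are bounded on $[0,L]$, uniformly in $n$.

\smallskip\noindent{\bf Step 4: The contradiction.}
Let $\mathcal I(s)$ be the value of the symplectic form, $dp\wedge dx$ or
$dv\wedge du$, on the pair $(\zeta_1,\zeta_3)$. Since $\Phi^L$ is the
identity near $\zeta^n$, we have $\mathcal I(L)=\mathcal I(0)$.

At a change of coordinates the symplectic forms correspond, and $\zeta_3$
transforms as a tangent vector up to terms bounded in $\zeta_1,\zeta_2$.
So $\mathcal I$ jumps by $O(1)$. Between these times, we differentiate
Hamilton's equations three times in $\e$. The terms containing $\zeta_3$
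cancel in $\mathcal I'$, and
\[
 \mathcal I'=3K'''[\zeta_1,\zeta_1,\zeta_2]
 +K''''[\zeta_1,\zeta_1,\zeta_1,\zeta_1].
\]
The only unbounded term on the right arises when all four derivatives fall
on $|u|^3$ in \eqref{eq:KS}. The fourth derivative of $(t^2+a^2)^{3/2}$ in
$t$ is $9a^4(t^2+a^2)^{-5/2}$. Hence, with $u_1$ the $u$-component of
$\zeta_1$,
\[
 \mathcal I'=-\frac{9B_k|v|^2}{16z_k^2}\,\frac{|u\wedge u_1|^4}{|u|^5}+O(1)
\]
on the collision intervals, and $\mathcal I'=O(1)$ elsewhere.

All $B_k$ are positive, and $|v|$ is bounded below. From
$\mathcal I(L)=\mathcal I(0)$ we conclude that the integral of
$|u\wedge u_1|^4|u|^{-5}$ over each collision interval is bounded
uniformly in $n$. The regularised flow is $C^1$, so $u$ and $u_1$ converge
as $n\to\infty$. By Fatou's lemma the integral is finite for the collision
orbit itself.

At the first collision time $s_c$, however, $u$ has a simple zero, and
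$u'(s_c)$ is parallel to $v$. By the choice of $\xi$, the integrand is at
least $c|s-s_c|^{-1}$ near $s_c$. This is a contradiction.
\end{proof}

\appendix
\section{Various proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:apriori} {\rm({\bf A priori bounds})}]
Let $z_*=\max_kz_k$. Since $T_\beta$ decreases with $\beta$, we may assume
$\kappa=2/(\pi z_*)$. Then $T\ge\frac{\pi z_*}2\sqrt{-\Delta}-Ch^{-2}$.
Choose a partition $\sum_{k=0}^M\theta_k^2=1$ with gradients $O(h^{-2})$.
For $k\ge1$, let $\theta_k$ equal $1$ on $B(r_k,h^2)$ and be supported in
$B(r_k,2h^2)$. By \eqref{eq:IMS},
\[
 H_U\ge\sum_{k\ge1}\theta_kK_k\theta_k+\theta_0(T-U_0)\theta_0,
\]
where
\[
 K_k=\frac{\pi z_*}2\Big(\sqrt{-\Delta}-\frac2{\pi|x-r_k|}\Big)-Ch^{-2},
 \quad U_0=U_+\one_{\supp\theta_0}+Ch^{-2}e^{-cd/h^2}.
\]
Since $U_0\le Ch^{-2}$, we get $H_U\ge-Ch^{-2}$. We also get
$U_0^4\le Ch^{-3}U_0^{5/2}$ and $U_0^3\le Ch^{-3}U_0^{3/2}$. The bound on
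$\Tr(H_U\gamma)$ follows by applying \eqref{eq:HLT} to
$\theta_k\gamma\theta_k$ and \eqref{eq:daub} to $\theta_0\gamma\theta_0$,
and then using \eqref{eq:young}. The balls and the exponential term
contribute $O(h^{-2})$.

Let $\gamma$ project onto a finite-dimensional space of functions
supported in $B(r_k,2h^2)$ on which $K_k$ is negative. By \eqref{eq:HLT}
and H\"older's inequality,
\[
 ch^{-2}(\Tr\gamma)^{4/3}\le c\int\rho_\gamma^{4/3}\le Ch^{-2}\Tr\gamma .
\]
So the dimension of this space is bounded. By \eqref{eq:daub}, $T-U_0$ has
at most $Ch^{-3}$ negative eigenvalues. The min-max principle gives
$\Tr\Pi\le Ch^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exchange} {\rm({\bf Exchange estimate})}]
We write the proof for one cluster. If there are several, Fatou's lemma
below is applied near each of them and the results are added. All
operators now act on $L^2(\R^3;\mathbb C^2)$.

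\smallskip\noindent{\bf Step 1: Local convergence to the Fermi sea.}
Let $\Gamma$ be almost minimal. For $z\in\R^3$ define
\begin{gather*}
 (S_zu)(x)=h^{-3/2}u((x-z)/h),\qquad\Gamma^z=S_z^*\Gamma S_z,\\
 P_z=\one(-\tfrac12\Delta<W_\infty(z)).
\end{gather*}
We claim that along a subsequence $\Gamma^z\to P_z$ strongly for almost
every $z$.

If $z$ is not a nucleus, $S_z^*H_WS_z$ converges to
$-\frac12\Delta-W_\infty(z)$ on $C_0^\infty$, and hence in the strong
resolvent sense. The limit has no eigenvalues. So $S_z^*\Pi S_z\to P_z$
strongly, where $\Pi=\one(H_W<0)$. The inequality
\[
 (\Gamma-\Pi)^2\le(1-\Pi)\Gamma(1-\Pi)+\Pi(1-\Gamma)\Pi
\]
gives $\Tr(|H_W|(\Gamma-\Pi)^2)\le\Tr(H_W(\Gamma-\Pi))=o(h^{-3})$. For
$u\in C_0^\infty$ we have $\int|S_zu\rangle\langle S_zu|\,dz\le C_uh^3$.
Thus, for bounded $K$ and $\delta>0$,
\[
 \int_K\|(\Gamma-\Pi)S_zu\|^2dz\le\delta^{-1}o(1)
 +2\int_K\|\one(|H_W|<\delta)S_zu\|^2dz .
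\]
The right side vanishes when $h\to0$ and then $\delta\to0$. A diagonal
argument proves the claim.

\smallskip\noindent{\bf Step 2: Proof of (i).}
We use the formula of Fefferman and de la Llave \cite{FL},
\[
 \frac1{|x-y|}=\frac1{\pi h^4}\int_0^\infty\frac{ds}{s^5}\int
 \one_{B(z,hs)}(x)\one_{B(z,hs)}(y)\,dz .
\]
Let $X$ be multiplication by $\one_{B(0,s)}$, and let $\|\cdot\|_2$ be the
Hilbert--Schmidt norm. Then
\[
 h^4\Ex(\Gamma)=\iint\|X\Gamma^zX\|_2^2\,\frac{ds\,dz}{2\pi s^5}.
\]
The same formula with $h=1$ shows that
\begin{equation}\label{eq:dirac}
 \int_0^\infty\|XP_zX\|_2^2\,\frac{ds}{2\pi s^5}
 =\frac12\int\frac{|P_z(y,0)|^2}{|y|}\,dy=\frac{W_\infty(z)^2}{\pi^3}.
\end{equation}
The last equality is Dirac's formula $k_F^4/(4\pi^3)$ for the exchange
energy density at Fermi momentum $k_F=(2W_\infty(z))^{1/2}$. Now (i)
follows from Step~1 and Fatou's lemma.

\smallskip\noindent{\bf Step 3: Small and large balls.}
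Let $N_X$ be the number of particles in $B(z,hs)$. Let $m$ and $v$ be its
mean and variance in the state $\Psi$. Then
\[
 -h^4I(\Psi)=\iint(m-v)\,\frac{ds\,dz}{2\pi s^5}.
\]
Since $m-v=m^2-\langle N_X(N_X-1)\rangle$, we have
$m-v\le\min\{m,m^2\}$. Also $\int m\,dz=\frac{4\pi}3s^3$. So the region
$s\ge s_1$ contributes at most $C/s_1$.

Put $n=h^3\rho_\Psi$. Then $\int n=1$ and
$\int\min\{n^{5/3},h^{-1}n^{4/3}\}\le C$. Write $n=n_1+n_2$ with
$n_1=n\one_{n\le A}$. We have $m\le Cs^3(n_1^*+n_2^*)(z)$, where $n_i^*$ is
the Hardy--Littlewood maximal function of $n_i$. The region $s\le s_0$
therefore contributes at most
\[
 C\int\big(s_0^2(n_1^*)^2+(n_2^*)^{4/3}\big)\le C(s_0^2A+A^{-1/3}+h).
\]
The choice $s_0=s_1=A=1$ proves the first part of (ii). With $A=1/s_0$,
both contributions are small when $s_0$, $1/s_1$ and $h$ are small.

\smallskip\noindent{\bf Step 4: A lower bound on the variance.}
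Let $\Gamma=\Gamma_\Psi$ be almost minimal. Fix $s$, and fix $z$ such that
$\Gamma^z\to P=P_z$. Let $k=Pk(1-P)$ be a non-zero operator of finite
rank. Let $b$ be the sum over all particles of $S_zkS_z^*$. By the Schwarz
inequality,
\[
 \sqrt v\,\big(\|b\Psi\|+\|b^*\Psi\|\big)\ge|\langle\Psi,[b,N_X]\Psi\rangle|
 =|\Tr([k,X]\Gamma^z)|\longrightarrow|\Tr(kXP)|.
\]
Write $k=\sum_i|\phi_i\rangle\langle\psi_i|$ with $P\psi_i=0$. The
anticommutation relations give
\[
 \|b\Psi\|\le\sum_i\|\phi_i\|\langle\psi_i,\Gamma^z\psi_i\rangle^{1/2}\to0 .
\]
Moreover $\|b^*\Psi\|^2=\|b\Psi\|^2+\Tr([k,k^*]\Gamma^z)\to\|k\|_2^2$.
Optimising over $k$, we obtain
\[
 \liminf v\ge\|(1-P)XP\|_2^2=\Tr(XP)-\|XPX\|_2^2.
\]
The limiting Thomas--Fermi density has integral $1$, so
$\int\Tr(XP_z)\,dz=\frac{4\pi}3s^3=\int m\,dz$. Fatou's lemma and
\eqref{eq:dirac} now give
\[
 \limsup\int_{s_0}^{s_1}\!\!\int(m-v)\,\frac{dz\,ds}{2\pi s^5}
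 \le\frac1{\pi^3}\int W_\infty^2 .
\]
Together with Step~3 this proves (ii).
\end{proof}

\end{document}
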